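\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fe}{\mathfrak e}
\newcommand{\err}{\mathrm{err}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

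\begin{document}

\title[Soliton resolution for non-integrable defocusing NLS]{The defocusing Schr\"odinger equation with a nonzero background: soliton resolution without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation $iq_t+\frac12q_{xx}=f(|q|^2)q$ with a nonzero background and a general smooth nonlinearity whose KdV limit is nondegenerate. We prove that every solution of small energy resolves, in the solitonic region, into at most countably many travelling waves and a remainder that tends to zero uniformly. We assume no integrability, no weighted decay, no genericity and no closeness to a chain of solitons. The proof finds a leading soliton by a KdV blow-up near the sonic line, and shows that the waves behind it can only increase its momentum, up to a small total error.
\end{abstract}

\maketitle
\tableofcontents

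\section{Introduction}

This paper deals with the long-time behavior of solutions to the Cauchy problem
\begin{align}
&iq_t+\tfrac12q_{xx}-f(|q|^2)q=0,\label{nls}\\
&q(x,0)=q_0(x),\qquad |q_0(x)|\to1,\quad x\to\pm\infty,\label{data}
\end{align}
where $f$ is a smooth real function with
\begin{equation}\label{hyp}
f(1)=0,\qquad f'(1)=1,\qquad \Gamma:=3+f''(1)\neq0 .
\end{equation}
The first two conditions normalize a defocusing background so that the speed of sound is $1$. The third says that long waves obey the Korteweg--de Vries (KdV) equation \cite{BGSS,CR}. It holds for all powers $f(\rho)=(\rho^p-1)/p$, $p>0$, and for all saturable laws $f(\rho)=(1+s)(\rho-1)/(1+s\rho)$, $s>0$.

For $f(\rho)=\rho-1$ the equation is integrable \cite{ZS}, and its asymptotics depend on $\xi=x/t$. In the solitonic region $|\xi|<1$, Cuccagna and Jenkins \cite{CJ}, following Vartanian \cite{Va}, proved that the solution resolves into dark solitons. Wang and Fan described the solitonless region $|\xi|>1$ in \cite{WF1}, and found Painlev\'e II asymptotics in the transition regions $|\xi|\approx1$ in \cite{WF2}. These works start from a Riemann--Hilbert problem. They therefore need the exactly cubic nonlinearity, and they use weighted data such as $q_0\in\tanh x+H^{4,4}(\R)$. The soliton resolution conjecture predicts that the decomposition into solitons needs neither.

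The results that do not use inverse scattering concern solutions that start near a given soliton, or near a well separated chain of solitons. For the cubic equation, B\'ethuel, Gravejat and Smets proved orbital stability of chains \cite{BGS1} and asymptotic stability of one dark soliton \cite{BGS2} in the energy space; see also \cite{GS,KM,HM}. For general $f$, the travelling waves were studied by Chiron \cite{Ch}, and stability results near the speed of sound are due to Berthoumieu \cite{Be}. Deift and Zhou \cite{DZ} treated non-integrable perturbations of the defocusing equation on a zero background, where there are no solitons. Recent resolution theorems for the KdV and Benjamin--Ono equations \cite{Ec,GGM} rely on integrability. We know of no published resolution theorem for \eqref{nls}--\eqref{data} with a non-cubic $f$. We prove one for all solutions of small energy.

\subsection{Main results}

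Write $q=\sqrt{1+\eta}\,e^{i\phi}$ and $u=\phi_x$, and put $F(\eta)=\int_0^\eta f(1+s)\,ds$. For $|\xi|<1$ close to $1$, equation \eqref{nls} has a small travelling wave $q_\xi(x-\xi t)$, whose even profile is determined by
\begin{equation}\label{tw}
(\eta_\xi')^2=8(1+\eta_\xi)F(\eta_\xi)-4\xi^2\eta_\xi^2,\qquad u_\xi=\frac{\xi\eta_\xi}{1+\eta_\xi}.
\end{equation}
It is a dark soliton when $\Gamma>0$.

\begin{theorem}\label{th}
Let $f$ satisfy \eqref{hyp}. There is $E_0>0$ such that the following holds whenever
\[
E(q_0):=\int_\R\big(|q_0'|^2+(|q_0|^2-1)^2\big)\,dx\le E_0 .
\]
The solution of \eqref{nls}--\eqref{data} is global. There are at most countably many speeds $\xi_j\in(-1,1)$, possibly none, and $C^1$ functions $x_j(t)$ with
\begin{equation}\label{param}
\sum_j(1-\xi_j^2)^{3/2}\le CE(q_0),\qquad x_j'(t)\to\xi_j,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\neq j),
\end{equation}
such that for every $\xi_0\in(0,1)$ the following asymptotics hold as $t\to+\infty$.
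\begin{itemize}
\item[{\rm I.}] Uniformly for $|x|\le\xi_0t$,
\[
q(x,t)=e^{i\vartheta(x,t)}\prod_{|\xi_j|\le\xi_0}q_{\xi_j}(x-x_j(t))+o(1),
\]
with a real phase $\vartheta$ such that $\partial_x\vartheta=o(1)$.
\item[{\rm II.}] The remainder $(r_1,r_2)=(\eta,u)-\sum_{|\xi_j|\le\xi_0}(\eta_{\xi_j},u_{\xi_j})(x-x_j(t))$ satisfies
\[
\frac1t\int_0^t\int_{|x|\le\xi_0s}\big(r_1^2+r_2^2+(\partial_xr_1)^2\big)\,dx\,ds\to0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Small energy does not make the problem perturbative, because solitons of arbitrarily small energy exist. The theorem allows infinitely many of them, each carrying an arbitrarily small fraction of the energy. At the scale of one such soliton, the rest of the solution can be arbitrarily large. The threshold $E_0$ does not depend on $\xi_0$.
\end{remark}

\begin{remark}
We make no claim about the region $|\xi|\ge1$ or about large energy. We obtain no rate, and we do not exclude that two speeds $\xi_j$ coincide.
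\end{remark}

\subsection{Plan of the proof}

We remove the solitons in $x>0$ one at a time, starting from the inside of the cone.

In Section \ref{sec2} we show that the remainder left after removing finitely many solitons obeys the momentum law up to integrable errors. Its cumulative momentum $S$ is then almost nonnegative.

In Section \ref{sec3} we suppose that the remainder does not vanish in the cone, and pass to KdV variables at the largest scale on which its front advances. A bound for $S$ ahead of the front implies polynomial bounds behind it, however large the rescaled energy is. This gives a KdV limit, in which a soliton emerges at the front. The spectral analysis of the limit is in Appendix \ref{app}.

In Section \ref{sec4} we prove that the largest such soliton survives forever in the original equation. The waves behind it enter the equation for its momentum with a positive sign. Its size cannot increase, by maximality, so their effect is integrable in time. The scheme is
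\[
w\xrightarrow{\ \text{Scaling}\ }N\xrightarrow{\ \text{KdV limit}\ }U\xrightarrow{\ \text{Front}\ }K_{\lambda_*}\xrightarrow{\ \text{Monotonicity}\ }Q_{p+1}\xrightarrow{\ \text{Removing}\ }w-Q_{p+1}.
\]

Several tools are borrowed. Weighted monotonicity goes back to Kato \cite{Ka}. Its combination with compactness and rigidity is due to Martel and Merle \cite{MM}, and the momentum was used in this way for dark solitons in \cite{BGS1,BGS2}. Proposition \ref{bounds} adapts the test function method of Mitidieri and Pohozaev \cite{MP}. We use the linear decay theorem of Pego and Weinstein \cite{PW}, and Marchenko's representation of reflectionless potentials \cite{Ma}. Reflectionless limits of the KdV flow were studied by Kotani \cite{Ko}.

\section{Conservation laws}\label{sec2}

\subsection{Hydrodynamic form}

For a pair $w=(w_1,w_2)$ put $\jb w^2=w_1^2+w_2^2+w_{1,x}^2$ and $\|w\|^2=\int\jb w^2dx$. The pair $v=(\eta,u)$ solves
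\begin{equation}\label{hyd}
\eta_t+(H_u)_x=0,\qquad u_t+\big(H_\eta-(H_{\eta_x})_x\big)_x=0,\qquad H=\frac{(1+\eta)u^2}2+F(\eta)+\frac{\eta_x^2}{8(1+\eta)} .
\end{equation}
The Cauchy problem is locally well posed in $q_0+H^1(\R)$ and conserves $\int H\,dx$ \cite{Zh,Ga}. Since $H$ is comparable to $\jb v^2$ while $\eta$ is small, the solution is global and
\[
\|v(t)\|\le\alpha/2,\qquad \alpha:=CE(q_0)^{1/2}.
\]
The identities below hold in distributions, by approximation with smooth solutions. Constants $c,C$ depend only on $f$ unless stated otherwise.

Put $\gamma=-3/(2\Gamma)$ and $\xi(\kappa)=\sqrt{1-\kappa^2}$, and let $Q_\kappa=(\eta_{\xi(\kappa)},u_{\xi(\kappa)})$. With $\eta_{\xi(\kappa)}(x)=\gamma\kappa^2G(\kappa x)$, equation \eqref{tw} becomes
\[
(G')^2=4G^2-2G^3+O(\kappa^2G^4).
\]
Thus $G$ depends smoothly on $\kappa^2$ and equals $2\sech^2$ at $\kappa=0$. Uniformly for small $\kappa$, $G(X)$ and its derivatives are $O(e^{-2|X|})$, and $G'(X)\ge ce^{-2|X|}$ for $X\le-1$.

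\begin{lemma}\label{rel}
Let $\tilde v$ be smooth in $x$, small, and solve \eqref{hyd} with right-hand sides $R_1,R_2$. Put $w=v-\tilde v$, $\tilde{\mathbf v}=(\tilde\eta,\tilde u,\tilde\eta_x)$, $\mathbf w=(w_1,w_2,w_{1,x})$ and
\[
\cH=H(\tilde{\mathbf v}+\mathbf w)-H(\tilde{\mathbf v})-\nabla H(\tilde{\mathbf v})\cdot\mathbf w,\qquad \cH_i=\partial\cH/\partial\mathbf w_i .
\]
Then
\begin{equation}\label{mom}
\begin{split}
(w_1w_2)_t+\big(\Pi-(w_1\cH_3)_x\big)_x={}&-\tilde{\mathbf v}_x\cdot\big(\nabla H(\tilde{\mathbf v}+\mathbf w)-\nabla H(\tilde{\mathbf v})-\nabla^2H(\tilde{\mathbf v})\mathbf w\big)\\
&-R_1w_2-R_2w_1,
\end{split}
\end{equation}
where
\[
\Pi=w_1\cH_1+w_2\cH_2+2w_{1,x}\cH_3-\cH=\tfrac12(w_1^2+w_2^2)+\tfrac38w_{1,x}^2+O\big((|\tilde{\mathbf v}|+|w_1|)\jb w^2\big).
\]
\end{lemma}

\begin{proof}
We have $w_{1,t}=-(\cH_2)_x-R_1$ and $w_{2,t}=-(\cH_1-\cH_{3,x})_x-R_2$. Multiply by $w_2$ and $w_1$, add, and use the chain rule for $\partial_x\cH$. The first term on the right of \eqref{mom} comes from the dependence of $\cH$ on $\tilde{\mathbf v}$.
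\end{proof}

\subsection{Removing solitons}

Consider $p\ge0$ modulated solitons $Q_j=Q_{\kappa_j(t)}(x-x_j(t))$, with Lipschitz parameters defined for large $t$. Put
\[
w=v-\sum_jQ_j,\qquad \omega_j=e^{-2\kappa_j|x-x_j|},\qquad\Omega=\sum_j\omega_j .
\]

\begin{definition}
The family is \emph{admissible} if each $\kappa_j$ has a small positive limit $\kappa_j^\infty$, if $|x_i-x_j|\to\infty$ for $i\ne j$, and if
\[
\cE(t)=\int\Omega\jb w^2dx+\sum_{i<j}\int\omega_i\omega_j^2\,dx+\sum_j\big(|x_j'-\xi(\kappa_j)|^2+|\kappa_j'|\big)
\]
is integrable at $+\infty$. We then call $w$ a \emph{remainder}.
\end{definition}

The empty family is admissible. Constants in front of error terms may depend on the family.

\begin{lemma}\label{asym}
A remainder has the following properties.
\begin{itemize}
\item[(a)] It solves \eqref{hyd} up to errors $\sum_{l\le2}\partial_x^lg_l$, where
\[
|g_l|\lesssim\Omega(\jb w+\jb w^2)+\sum_{i<j}\omega_i\omega_j+\sum_j\big(|x_j'-\xi(\kappa_j)|\,\omega_j+|\kappa_j'|\,\omega_j^{1/2}\big).
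\]
In particular $\|g_l\|_{L^1(\R\times[t,t+1])}\to0$.
\item[(b)] It satisfies \eqref{mom} with $\tilde v=0$, up to errors $\sum_{l\le2}\partial_x^lh_l$ with $\|h_l(t)\|_{L^1}\lesssim\cE(t)$.
\item[(c)] $w(x_j(t)+\cdot,t)\rightharpoonup0$, $\|w(t)\|\le\alpha$ for large $t$, and $\sum_j(\kappa_j^\infty)^3\le C\alpha^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The residual of $\tilde v=\sum Q_j$ is bounded by the two sums in (a). Also
\[
|\nabla H(\tilde{\mathbf v}+\mathbf w)-\nabla H(\tilde{\mathbf v})-\nabla H(\mathbf w)|\lesssim\Omega(\jb w+\jb w^2).
\]
This gives (a). For (b), replacing $\tilde{\mathbf v}$ by $0$ in \eqref{mom} costs $O(\Omega\jb w^2)$. The residual terms are bounded by the Cauchy--Schwarz inequality and $\omega_i\omega_j|w|\le\omega_i|w|^2+\omega_i\omega_j^2$. Finally, $w$ is uniformly continuous in $t$ with values in $H^{-3}$, so $\cE\in L^1$ gives the weak convergence. Hence $\|v\|^2=\sum\|Q_j\|^2+\|w\|^2+o(1)$, which gives the rest of (c).
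\end{proof}

\subsection{The momentum function}

Fix $b=\frac1{10}$ and $k(x)=\frac b2e^{-b|x|}$.

\begin{lemma}\label{S}
For each remainder there is a constant $P$ such that
\[
S(t,y)=\int_{-\infty}^yk*(w_1w_2)\,dx-P
\]
satisfies, with $o(1)\to0$ as $t\to\infty$ uniformly in the other variables,
\begin{align}
&(\partial_t+V\partial_y)S\le-c\,k*\jb w^2+O(\cE(t)),\qquad|V|\le\tfrac34,\label{S1}\\
&S(t',y')\le S(t,y)+o(1),\qquad|y'-y|\le\tfrac34(t'-t),\label{S2}\\
&S(t,y)\ge c\int_t^\infty(k*\jb w^2)(y,t')\,dt'-o(1),\label{S3}\\
&S(t,y)=o(1),\qquad|y|\le t/2.\label{S4}
\end{align}
\end{lemma}

\begin{proof}
For $\tilde v=0$ we have $\cH_3=w_{1,x}/(4+4w_1)$, so $\Pi-Vw_1w_2-b|w_1\cH_3|\ge c\jb w^2$. With $|k'|\le bk$ this gives \eqref{S1} and \eqref{S2}. Since $S$ is bounded, \eqref{S2} shows that $S(t,y)$ has a limit as $t\to\infty$ which does not depend on $y$. Choose $P$ so that the limit is $0$. Then \eqref{S3} follows from \eqref{S1} with $V=0$. The upper bound in \eqref{S4} follows by comparison with $S(t/4,0)$.
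\end{proof}

Let $S^*(t,y)=\sup_{0\le y'\le y}S(t,y')_+$, with $S^*=0$ for $y<0$. Applying \eqref{S2} on the lines $y=\mathrm{const}$ gives the following principle.
\begin{itemize}
\item[(P)] If $S\le m$ along a curve directed forward in time, and $S^*\le m$ at its initial point, then $S^*\le m+o(1)$ along the curve.
\end{itemize}

\section{KdV asymptotics near the sonic line}\label{sec3}

\subsection{Scaling}

A \emph{frame} consists of a small scale $\eps>0$ and a center $(x_*,t_*)$ with $x_*\ge0$. We put
\[
T=\tfrac18\eps^3(t-t_*),\quad X=\eps\big((t-t_*)-(x-x_*)\big),\quad w=\gamma\eps^2N,\quad (S,S^*)=\gamma^2\eps^3(\cS,\cS^*).
\]
The $X$ axis points into the cone, and \emph{ahead} means at larger $X$. Thus $\cS^*(T,Y)$ bounds $\cS$ ahead of $Y$, as far as the line $x=0$.

From now on all times $t$ are large in terms of $w$ and $\eps$. We write $\err$ for the errors of Lemma \ref{asym}. Their contributions, and the errors in Lemma \ref{S}, are included in $o(1)$. So are the contributions of the region $x<-t/2$ to integrals with a weight that decays exponentially away from a point with $x\ge0$. Along a sequence $(w_n,\eps_n)$ we only use times beyond thresholds $t_n^0$. These are so large that all such errors tend to zero as $n\to\infty$, uniformly for scales at least $\eps_n/n$.

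For a pair $z$ define
\[
\bar z=\tfrac12(z_1+z_2),\qquad D[z]=\eps^{-2}(z_2-z_1)^2+z_{1,X}^2,\qquad e[z]=z_1^2+\eps^2D[z].
\]
In this section $D=D[N]$ and $e=e[N]$. Note that $\eps^2|N_1|\lesssim\alpha$. Since $-2\gamma\Gamma=3$, the half-sum of the equations \eqref{hyd} becomes
\begin{equation}\label{eqN}
\bar N_T+\big(3N_1^2+g+(G_1)_{XX}\big)_X=\err,\qquad |g|\lesssim\alpha N_1^2+\eps|N_1|D^{1/2}+\eps^2D,
\end{equation}
and the momentum law becomes
\begin{equation}\label{eqM}
(N_1N_2)_T+\big(\cF+(G_2)_{XX}\big)_X=\err,\qquad\cF=-4\eps^{-2}(N_2-N_1)^2-3N_{1,X}^2+O(|N_1|e).
\end{equation}
Here $G_i=\int_0^{N_1}is^{i-1}(1+\gamma\eps^2s)^{-1}ds=(1+O(\alpha))N_1^i$ for $i=1,2$. With $k_\eps=\eps^{-1}k(\cdot/\eps)$,
\begin{equation}\label{eqS}
\cS_X=-k_\eps*(N_1N_2),\qquad\cS_T=k_\eps*\big(\cF+(G_2)_{XX}\big)+\err .
\end{equation}

Let $\chi_Y(X)=\sech5(X-Y)$. We have $N_1N_2=-(1-\eps^2b^{-2}\partial_X^2)\cS_X$ and $N_1^2\le2N_1N_2+\eps^2D$. Therefore
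\begin{equation}\label{loc}
\Big|\int\chi_YN_1N_2\Big|\lesssim\int\chi_Y|\cS|,\qquad\int\chi_Ye\lesssim\int\chi_Y|\cS|+\eps^2\int\chi_YD .
\end{equation}

\begin{lemma}\label{cubic}
Suppose that $\eps^2|z_1|\lesssim\alpha$ and $\int\chi_Yz_1^2\le\mu(Y)+C\eps^2\int\chi_YD[z]$ for all $Y$. If $\psi>0$, $|\psi'|\le4\psi$ and $\beta>0$, then
\[
\int\psi|z_1|^3\le(\beta+C\alpha)\int\psi D[z]+C_\beta\int\psi(Y)\big(\mu^{1/2}+\mu^{2/3}\big)(Y)\Big(\int\chi_Yz_1^2\Big)dY .
\]
\end{lemma}

\begin{proof}
Put $A=\int\chi_Yz_1^2$ and $A'=\int\chi_YD[z]$. If $A\ge2\mu(Y)$, then $\int\chi_Y^2|z_1|^3\lesssim\alpha\eps^{-2}A\lesssim\alpha A'$. Otherwise we use the Sobolev bound $\int\chi_Y^2|z_1|^3\lesssim A^{5/4}(A+A')^{1/4}$ and Young's inequality. Now integrate against $\psi(Y)\,dY$.
\end{proof}

Put $\cS^\flat=k*\cS$ and $\psi=(k*k_\eps)(\cdot-Y)$, so that $|\psi'|\le b\psi$. From \eqref{eqS}, \eqref{loc} and Lemma \ref{cubic} we obtain, for $0\le V\le1$,
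\begin{equation}\label{kato}
\begin{split}
(\partial_T+V\partial_Y)\cS^\flat(T,Y)+\int\psi D\le{}&\Big(5b^2-\frac V2\Big)\int\psi N_1^2\\
&+C\int\psi(Y')\big(\mu^{1/2}+\mu^{2/3}\big)(Y')\Big(\int\chi_{Y'}N_1^2\Big)dY'+\err,
\end{split}
\end{equation}
where $\mu(Y')=C\int\chi_{Y'}|\cS|$.

\subsection{Bounds behind a front}

\begin{proposition}\label{bounds}
Let $A,h>0$ and suppose that $\cS^*(T,0)\le A$ for $-1-h\le T\le h$. Then for all $Y\in\R$,
\begin{equation}\label{poly}
\sup_{-1\le T\le0}\int k(X-Y)|\cS|\,dX+\int_{-1}^0\!\int k(X-Y)(N_1^2+D)\,dX\,dT\le C_{A,h}(1+|Y|)^9 .
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{S1} with $V=0$ reads $c\,k_\eps*e\le-(\partial_X+\frac18\eps^2\partial_T)\cS+\err$. By \eqref{S3}, \eqref{S4} and the hypothesis, $\iint e$ is therefore bounded on unit boxes in $\{X\ge1,\ x\ge-t/3\}$, for times slightly inside the given interval. In $x<-t/3$ the bound $\|w\|\le\alpha$ suffices, because $|X|\gtrsim\eps t$ there.

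Subtract $C_0\eps^2$ times \eqref{eqM} from \eqref{eqN}, with $C_0$ a large constant. This gives a law with a positive flux:
\[
\varrho_T+(\mathcal J+\mathcal G_{XX})_X=\err,\qquad e\le\mathcal J\lesssim e,\qquad|\varrho|+|\mathcal G|\lesssim e^{1/2}.
\]
Let $R\ge1$. We test with $\Psi=\tau(T)^2g_R(X)$, where $\tau$ is a cutoff equal to $1$ near $[-1,0]$, $g_R=(1+X/2R)_+^8$ for $X\le1$, and $g_R=0$ for $X\ge2$. The part $X\ge1$ is already bounded, so the Cauchy--Schwarz inequality gives
\[
\iint_{X<1}\Psi_Xe\lesssim1+\iint_{X<1}\frac{\Psi_T^2+\Psi_{XXX}^2}{\Psi_X}\lesssim R^2 .
\]
Hence $\iint_{|X|\le R}\tau^2e\lesssim R^3$.

Let $R=1+|Y|$ and $I(T)=\cS^\flat(T,Y)+2$. Since $\cS\ge-1$, we have $I\ge1$, $I\ge\int k(X-Y)|\cS|$ and $\mu(Y')\lesssim Ie^{b|Y'-Y|}$. By the first identity in \eqref{eqS}, $I\lesssim R^3$ at some time slightly before $-1$. Now \eqref{kato} with $V=0$ gives
\[
I'+\int\psi D\lesssim I^{2/3}\int e^{-b|X-Y|/3}N_1^2\,dX+\err .
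\]
Thus $I^{1/3}\lesssim R^3$ on $[-1,0]$, and a second integration bounds $\iint\psi D$.
\end{proof}

\subsection{Decay ahead of a front}

\begin{lemma}\label{shadow}
There is $m_0>0$ with the following property. Let $V,h,L>0$, let $\eps$ be small in terms of $V$ and $L$, and suppose that
\begin{equation}\label{line}
\cS^*(T,VT)\le m_0V^{3/2},\qquad T_1-h\le T\le0 .
\end{equation}
Then for $T_1+1\le T\le-h$,
\begin{align}
\cS^\flat(T,VT+L)&\le\cS^\flat\big(T_1,VT_1+L+\tfrac V2(T-T_1)\big)+CV^{3/2}e^{-cL\sqrt V}+o(1),\label{sh1}\\
\cS^*(T,VT+L)&\le\cS^*\big(T_1,VT_1+\tfrac L4+\tfrac V4(T-T_1)\big)+CV^{3/2}e^{-cL\sqrt V}+o(1).\label{sh2}
\end{align}
Here $C$ depends only on a lower bound for $hV^{3/2}$. In \eqref{sh1} the smoothing is taken at scale $\eps\sqrt V$, the point on the left has $x\ge0$, and the first term on the right is omitted if its point has $x<0$.
\end{lemma}

\begin{proof}
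Replacing $\eps$ by $\eps\sqrt V$, we may take $V=1$. Integrate \eqref{kato} along the line of speed $\frac12$ that ends at $(T,T+L)$. If this line crosses $x=0$, start there and use \eqref{S4}. Proposition \ref{bounds} applies along the line in \eqref{line}. At a bounded distance ahead of that line, and beyond, we have $\mu\lesssim m_0$. For small $m_0$, this part of the last integral in \eqref{kato} is absorbed by the term before it. The remaining part contributes $O(e^{-b(L+(T-T')/2)})$ per unit of time near $T'$, by \eqref{poly}. Summation gives \eqref{sh1}.

For \eqref{sh2} we may assume $L\ge1$. At time $T'=T-\eps^2L/16$, the backward cone \eqref{S2} of a point $(T,Y)$ contains the interval of half-width $3L/8$ centered at $Y-L/2$. Since $\cS\ge-o(1)$,
\[
\cS(T,Y)\le(1-e^{-3bL/8})^{-1}\cS^\flat(T',Y-L/2)+o(1).
\]
Apply the first part of the proof to the right side, for every $Y\ge T+L$. At time $T_1$, bound $\cS^\flat$ by $\cS^*$ and an exponentially small tail, using \eqref{line} and \eqref{poly}.
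\end{proof}

Let $\ell$ be the constant of Lemma \ref{kaplan} below. Let $\theta>0$ be small; it is fixed in Section \ref{close}, before $\alpha$.

\begin{definition}
A remainder \emph{advances at scale} $\eps$ if there are frames of scale $\eps$, with arbitrarily large $t_*$, in which
\begin{equation}\label{push}
\cS^*(T,0)\le2\theta\ \text{ for all }T\in[-1,0],\qquad\cS^*(T,3\ell)\ge1\ \text{ for some }T\in[0,1].
\end{equation}
\end{definition}

This forces $\eps^3\lesssim\alpha^2$. We call the center of a frame a \emph{$V$-record} if \eqref{line} holds with $h=\frac12$ and some $T_1\le-10$, and
\[
\cS^*(0,-2)\ge\tfrac14m_0V^{3/2},\qquad\cS^*(T_1,\tfrac45VT_1)\le\tfrac32\theta .
\]

\begin{corollary}\label{record}
There is $V_1=V_1(\theta)$ such that, for small $\eps$, the following hold.
\begin{itemize}
\item[(a)] At a $V$-record with $V\ge V_1$, \eqref{push} holds in the frame centered at $(T,X)=(-\frac12,-\frac V4)$.
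\item[(b)] If $w$ does not advance at scale $\eps$, then $\limsup_{t\to\infty}S^*(t,(1-V_1\eps^2)t)\le C_\theta\eps^3$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), use \eqref{sh2} with $L=V/4$. For (b), fix a frame with $t_*$ large and consider the points with $T\ge0$, $x\ge0$ and $\cS\ge m_0V_1^{3/2}$. Suppose that $X-V_1T$ is unbounded above on this set. Then there are arbitrarily late points of the set at which $X-V_1T$ is large and maximal among all earlier points. They are $V_1$-records: we take for $T_1$ a fixed time, and then the last point in the definition lies in $x<0$. This contradicts (a). So $X-V_1T$ is bounded above, which gives (b).
\end{proof}

\subsection{The KdV limit}

We now consider sequences of remainders and frames with $\alpha_n\to0$, $\eps_n\to0$, $x_{*,n}\ge t_{*,n}/4$ and $\eps_n^3(t_{*,n}-t_n^0)\to\infty$. We pass to subsequences freely.

\begin{proposition}\label{limit}
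Let $\mathcal I$ be an open interval. Suppose that on each compact subinterval, $\cS_n^*(T,Y)$ is bounded for some $Y$. Then $N_{1,n}\to U$ in $L^3_{\rm loc}$ and $\cS_n\to\cS$ in $L^1_{\rm loc}$. Also $\bar N_n\to U$, locally uniformly in $T$, against smooth exponentially decaying functions of $X$. The limit satisfies
\begin{align}
&U_T+(U_{XX}+3U^2)_X=0,\qquad U\in L^\infty_{\rm loc}(\mathcal I;L^2(Y,\infty))\cap L^2_{\rm loc}(\mathcal I;H^1_{\rm loc})\ \text{ for all }Y,\label{kdv}\\
&\cS=\sigma(T)+\int_X^\infty U^2,\qquad\sigma\ge0,\qquad\cS_T\le-2U_X^2+C|U|^3+(U^2)_{XX}.\label{kdvS}
\end{align}
Moreover:
\begin{itemize}
\item[(T)] If $\cS\le m$ a.e.\ on $(T_0-h,T_0)\times(Y_0-h,Y_0)$ and $(T_n,Y_n)\to(T_0,Y_0)\in\mathcal I\times\R$, then $\limsup\cS_n(T_n,Y_n)\le m$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{poly}, $N_1$ is bounded in $L^2H^1_{\rm loc}$ and $\eps^2D\to0$ in $L^1_{\rm loc}$. By \eqref{eqN} and \eqref{loc}, the time derivative of $\bar N$, tested in $X$, is the sum of a bounded function and one that tends to zero in $L^1$. This gives the convergence of $\bar N$, the convergence of $N_1,N_2$ in $L^2_{\rm loc}$, and the KdV equation.

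On the set of times where $\eps^2\int\chi_YD\le1$, \eqref{loc} shows that $N_1$ is locally bounded in $L^\infty L^2\cap L^2H^1\subset L^6$. At the other times $\int\chi_Y|N_1|^3\lesssim\alpha_n\int\chi_YD$. Hence the convergence holds in $L^3_{\rm loc}$. The statements on $\cS$ and the bounds on $U$ now follow from \eqref{eqS}, \eqref{poly} and \eqref{S3}.

For (T), let $g$ be a smooth probability density supported in $(Y_0-h,Y_0-h/2)$. By \eqref{S2}, $\cS_n(T_n,Y_n)\le\int g\,\cS_n(T_n')+o(1)$ for some $T_n'=T_n-O(\eps_n^2)$. By \eqref{eqS}, the derivative of $\int g\,\cS_n$ is bounded above by a sequence that converges in $L^1(dT)$. It remains to compare with a time slightly before $T_0$ at which $\cS_n$ converges.
\end{proof}

We call a time \emph{generic} if $\cS_n(T,\cdot)$ converges in $L^1_{\rm loc}$ and $T$ is a Lebesgue point of the limit. Almost every time is generic. Define
\[
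\lambda(U)=\inf\{\lambda\ge0:\ -\partial_X^2-U(T)\ge-\lambda^2\text{ on }C_c^\infty(\R)\text{ for all }T\in\mathcal I\}\in[0,\infty].
\]

We need one consequence of \eqref{kdvS}. Let $\varphi$ be the cube of a fixed smooth step from $0$ to $1$, dilated to rise on an interval $W$ of length $l\ge1$. Put $I=\int\varphi'\cS=\sigma+\int\varphi U^2$ and $M=\int_WU^2$. Then
\begin{equation}\label{growth}
I'\le Cl^{-1}(1+I)M .
\end{equation}
Indeed, $\varphi'\lesssim l^{-1}\varphi^{2/3}$ and $|\varphi''|\lesssim l^{-2}\varphi^{1/3}$. With $d=\int\varphi'U_X^2$, H\"older's inequality gives
\[
\sup\varphi'U^2\lesssim(l^{-1}I^{2/3}M^{1/3}d)^{1/2}+l^{-2}I^{1/3}M^{2/3},\qquad\int\sqrt{\varphi'}\,U^2\lesssim l^{-1/2}I^{1/3}M^{2/3}.
\]
So $C\int\varphi'|U|^3\le d+C'l^{-1}(1+I)M$, and \eqref{growth} follows. Sending $W$ to $+\infty$ shows that $\sigma$ is nonincreasing.

\begin{lemma}\label{kaplan}
There are $\ell\ge1$ and $\lambda_0\in(0,1)$ such that, after decreasing $m_0$, the following holds. Let $(U,\cS)$ satisfy \eqref{kdv}--\eqref{kdvS} on $(-1,2)$, with $\lambda(U)\le\lambda_0$ and $\cS\le m_0$ on $(-1,0)\times(0,\infty)$. Then $\cS\le\frac12$ on $(-1,2)\times(2\ell,\infty)$.
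\end{lemma}

\begin{proof}
Take $W=[\ell,2\ell]$. Suppose that $I$ first reaches $\frac12$ at a time $T'$. By \eqref{growth}, $\ell^{-1}\int_0^{T'}M\,dT\ge c$. Let $\Psi=g(X/\ell)^8$, where $g\ge0$ is supported in $[0,4]$, is smooth on $(0,\infty)$, and equals $X$ on $[0,2]$. Before time $T'$ we have $\int_{2\ell}^\infty U^2\le\frac12$, so
\[
\frac d{dT}\int\Psi U=\int(3\Psi'U^2+\Psi'''U)\ge c\ell^{-1}M-C\ell^{-1}.
\]
Hence $\int\Psi U(T')\ge c-C\ell^{-1}-C(\ell m_0)^{1/2}$. On the other hand, the test function $\sqrt\Psi$ gives $\int\Psi U(T')\le C\ell^{-1}+C\lambda_0^2\ell$. This is a contradiction if $\ell$ is large and then $m_0,\lambda_0$ are small.
\end{proof}

\subsection{Formation of a leading soliton}\label{form}

Until the end of Section \ref{close} we assume that
\begin{equation}\label{stand}
\alpha_n\to0,\qquad w_n\text{ advances at scale }\eps_n/2\text{ but not at scale }\eps_n .
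\end{equation}
We take $t_n^0$ so large that \eqref{push} fails in all later frames of scale $\eps_n$. A sequence of such frames is \emph{quiet} on an open interval $\mathcal I$ if, for every compact $\mathcal I'\subset\mathcal I$,
\[
\lim_{Y\to+\infty}\limsup_{n\to\infty}\sup_{T\in\mathcal I'}\cS_n^*(T,Y)\le\theta .
\]

\begin{lemma}\label{extend}
A sequence that is quiet on $(T_a,T_b)$, with $T_b-T_a>1$, is quiet on $(T_a,\infty)$.
\end{lemma}

\begin{proof}
Since \eqref{push} fails, $\cS_n^*\le1$ far ahead up to time $T_b+\frac12$. So Proposition \ref{limit} applies up to that time. By dominated convergence, $\int M\,dT\to0$ in \eqref{growth} as $W$ moves to $+\infty$. Thus $\cS(T,Y)\le\theta+o(1)$ as $Y\to\infty$, locally uniformly in $T$. By (T) and (P), the sequence is quiet up to $T_b+\frac12$. Now iterate.
\end{proof}

Let $\lambda_*$ be the supremum of $\lambda(U)$ over all limits of sequences that are quiet on a half-line $(T_a,\infty)$, $T_a\ge-\infty$. Put $K_\lambda(X)=2\lambda^2\sech^2\lambda X$.

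\begin{proposition}\label{entry}
We have $\lambda_0/2\le\lambda_*\le V_1^{1/2}$. Some sequence that is quiet on $\R$ has the limit $K_{\lambda_*}(X-4\lambda_*^2T)$.
\end{proposition}

\begin{proof}
Take frames of scale $\eps_n/2$ in which \eqref{push} holds. At scale $\eps_n$ they are quiet on $(-8,0)$, hence on $(-8,\infty)$. If the limit had $\lambda(U)\le\lambda_0/2$, then Lemma \ref{kaplan} at scale $\eps_n/2$, with (T) and (P), would contradict \eqref{push}. So $\lambda_*\ge\lambda_0/2$.

Let $U$ be any limit of a quiet sequence with $\lambda(U)>\lambda_0/3$, and let $\lambda_0^2/4\le V<4\lambda(U)^2$. We may assume that $\theta$ is small compared with $m_0\lambda_0^3$. Let $\mathcal A$ be the set of Lebesgue points of $\cS$, later than a fixed time, at which $\cS>\frac12m_0V^{3/2}$. On bounded time intervals $X$ is bounded above on $\mathcal A$.

We claim that $X-VT$ is unbounded above on $\mathcal A$. Otherwise (T) and (P) give \eqref{line} along a line of speed $V$, on any bounded time interval and for large $n$. Pass to the limit in \eqref{sh1}. For $V'>V$ and generic $T_1$ this yields
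\[
\limsup_{T\to\infty}\int_{V'T}^\infty U^2\,dX\le2\big(\sigma(T_1)-\sigma(\infty)\big).
\]
The right side tends to zero as $T_1\to\infty$. This contradicts Proposition \ref{speed}, and the claim follows.

So there are arbitrarily late points of $\mathcal A$ at which $X-VT$ is large and within $1$ of its supremum over the earlier points. Shift such a point ahead by $2$. By (T), (P) and quietness, it is then a limit of $V$-records of $w_n$. Corollary \ref{record}(a) gives $V<V_1$, and hence $\lambda_*\le V_1^{1/2}$.

Now let $V\uparrow4\lambda(U)^2$ and $T_1\to\infty$, and take these records much later than $T_1$. A diagonal sequence of frames centered at them is quiet on $(-\infty,0)$ by \eqref{sh2}, hence on $\R$. Its limit $\tilde U$ is a limit of translates of $U$, so $\lambda(\tilde U)\le\lambda(U)$. By (T) and the lower bound at a record, $\tilde U$ does not vanish identically on $T<0$. By \eqref{sh1},
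\[
\int_{4\lambda(U)^2T+L}^\infty\tilde U^2\,dX\le C_he^{-cL},\qquad T\le-h,\quad L>0 .
\]
By Proposition \ref{rigid}, translates of $\tilde U$ converge to the soliton $K_{\lambda(U)}$ as $T\to-\infty$. We conclude by two more diagonal extractions, the second with $\lambda(U)\to\lambda_*$. They preserve quietness because \eqref{sh2} is uniform.
\end{proof}

\section{Long-time analysis of the leading soliton}\label{sec4}

We work in the frames of Proposition \ref{entry} and replace $\eps_n$ by $\lambda_*\eps_n$. The limit is now $K_1(X-4T)$. Quiet sequences have level at most $C\theta$, and all their limits satisfy
\begin{equation}\label{max}
\lambda(U)\le1 .
\end{equation}
We omit the index $n$. The constants below are chosen in the order $R_0,B,\beta,L,\delta,\theta$, and then $n$ is taken large.

\subsection{Modulation}

The rescaled soliton $\Phi_\lambda(X)=Q_{\eps\lambda}(X/\eps)/(\gamma\eps^2)$ has speed $V(\lambda)=4\lambda^2+O(\eps^2)$. Both of its components are $K_\lambda+O(\eps^2e^{-2\lambda|X|})$, and its momentum is
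\[
\cP(\lambda)=\int\Phi_1\Phi_2\,dX=\tfrac{16}3\lambda^3+O(\eps^2).
\]
Write $\Phi\circ z=\Phi_1z_2+\Phi_2z_1$. Fix an odd $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta K_1'\ne0$. With $y=X-Y(T)$ we decompose
\begin{equation}\label{orth}
N=\Phi_{\lambda(T)}(y)+z,\qquad\int\Phi_\lambda\circ z\,dX=0,\qquad\int\zeta(y)\bar z\,dX=0 .
\end{equation}
Let $|z|_*$ be the supremum of $\int g(y)\bar z\,dX$ over all $g$ with $|g^{(i)}(y)|\le e^{-|y|}$ for $i\le3$. By the implicit function theorem, Lipschitz parameters $\lambda,Y$ exist as long as $|\lambda-1|+|z|_*$ stays small.

Fix a large constant $R_0$. Let $T^*\le\infty$ be maximal such that, on $[-3,T^*]$,
\begin{equation}\label{boot}
\begin{gathered}
|\lambda-1|+|z|_*\le\delta,\qquad\cS^*(T,Y(T)+R_0)\le m_0,\\
|Y(T)-Y(T')-4(T-T')|\le1\quad\text{for }|T-T'|\le1 .
\end{gathered}
\end{equation}
By Propositions \ref{limit} and \ref{entry}, $T^*\to\infty$ as $n\to\infty$. From now on $D=D[z]$, $e=e[z]$, $\omega=e^{-2\lambda|y|}$ and
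\[
\cN(T)=\int\omega e\,dX,\qquad\cL(T)=\int e^{-3|y|}e\,dX .
\]

\begin{lemma}\label{uniform}
For large $n$ the following hold.
\begin{itemize}
\item[(a)] Any sequence of frames centered at points $(T,Y(T))$ with $0\le T\le T^*$ is quiet on $\R$.
\item[(b)] In these frames \eqref{poly} holds with a constant $B$ independent of $\theta$ and $\delta$.
\item[(c)] There is a bounded function $\fe(T)\ge0$ with $\int_0^{T^*}\fe=o(1)$ that dominates the errors caused by the earlier solitons: in $L^1(\R)$ for the momentum law of $z$, and in $L^1(|y|\le1/\eps)$ for the equation of $z$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{boot}, hypothesis \eqref{line} holds on the line of speed $1$ that ends at $(T,Y(T)+R_0+1)$. So (a) follows from \eqref{sh2} and Lemma \ref{extend}.

The limits in (a) satisfy \eqref{max}. Apply Lemma \ref{kaplan} at scale $\eps/\lambda_0$, and then (T) and (P). This shows that $\cS^*\le\lambda_0^{-3}$ at distance $R_0+C$ ahead of the center, for a further time $\lambda_0^3$. Proposition \ref{bounds} gives (b).

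For (c), let $Q_{p+1}$, $x_{p+1}$, $\omega_{p+1}$ denote the new soliton, its position and its weight in the original variables. Apply Lemma \ref{rel} with $\tilde v=\sum_{j\le p+1}Q_j$. As in Lemma \ref{asym}, all the errors are bounded by a multiple of $\cE(t)+\int\Omega\,\omega_{p+1}^2dx$, with a constant depending on $w$ and $\eps$. By the first condition in \eqref{orth}, $\int Q_{p+1}\circ w\,dx$ is bounded below. This has two consequences. First, $\omega_j(x_{p+1})\lesssim\int\omega_j\jb w^2dx$. Second, by Lemma \ref{asym}(c), $|x_{p+1}-x_j|$ is uniformly large at late times.

If $\kappa_j^\infty\le\frac32\eps$, then $\omega_{p+1}^2$ decays faster than $\omega_j$, so $\int\omega_j\omega_{p+1}^2dx\lesssim\omega_j(x_{p+1})\lesssim\cE(t)$. If $\kappa_j^\infty>\frac32\eps$, the mean rescaled speed of $Q_j$ on unit intervals exceeds $8$, while that of $Q_{p+1}$ is at most $5$. Then $\iint\omega_j\omega_{p+1}^2\,dx\,dt$ is exponentially small in the least distance between the two solitons. In both cases the time integral tends to zero as the starting time tends to infinity. This is uniform in $\lambda,Y$ subject to \eqref{orth}--\eqref{boot}, and locally uniform in $\eps$. So it is ensured by the choice of $t_n^0$.
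\end{proof}

Implicit constants may now depend on $R_0$ and $B$. We also include in $\fe$ the exponentially small contributions of $x<-t/2$. Subtracting the equation of the soliton gives
\begin{equation}\label{eqz}
\bar z_T+\Big(6K_\lambda z_1+g+\big((1+O(\alpha))z_1\big)_{XX}\Big)_X=(Y'-V)\bar\Phi_X-\lambda'\partial_\lambda\bar\Phi+\err,
\end{equation}
with $|g|\lesssim e+\eps\omega(|z_1|+D^{1/2})$. Lemma \ref{rel} becomes
\begin{equation}\label{momz}
(z_1z_2)_T+(\cF+\mathcal R_X)_X=-\Sigma+(Y'-V)\,\Phi_X\circ z-\lambda'\,\partial_\lambda\Phi\circ z+\err,
\end{equation}
where
\begin{align*}
\cF&=-4\eps^{-2}(z_2-z_1)^2-3z_{1,X}^2+O\big((\omega+|z_1|)e\big),\qquad|\mathcal R|\le3|z_1z_{1,X}|+C\eps^2\omega z_1^2,\\
\Sigma&=6\Phi_{1,X}z_1^2+O\big(\omega\,((\alpha+\eps)z_1^2+\eps|z_1|D^{1/2}+\eps^2D)\big).
\end{align*}
The main term of $\Sigma$ comes from $\tilde\eta_x\big(\frac12w_2^2+\frac12f''(1)w_1^2\big)+\tilde u_xw_1w_2$ in \eqref{mom}. It is positive behind the soliton.

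Since $\|z\|_{L^2}\lesssim\eps^{-3/2}$ and $\Phi_1-\Phi_2=O(\eps^2\omega)$, the integrals of $\Phi\circ z$, $\Phi_X\circ z$ and $\partial_\lambda\Phi\circ z$ against the weights used below are all $O(|z|_*+\eps^{1/2})=O(\delta)$. They are also $O(\cL^{1/2})$. Differentiating the second condition in \eqref{orth} gives
\begin{equation}\label{modY}
|Y'-V(\lambda)|\lesssim\cL^{1/2}+\cL+\fe .
\end{equation}
The first condition gives $\int N_1N_2=\cP(\lambda)+\int z_1z_2$. The left side is conserved up to $O(\fe)$, so \eqref{momz} yields
\begin{equation}\label{modl}
\frac d{dT}\cP(\lambda)=\int\Sigma\,dX+O(\cL+\delta|\lambda'|+\fe),\qquad|\lambda'|\lesssim\cN+\fe .
\end{equation}

\subsection{Two monotonicity formulas}

For $L\ge1$ choose a smooth $\varphi_L$ with $\varphi_L(-\infty)=0$ and
\[
\varphi_L'(y)\simeq\min\big(e^{4y},e^{by},e^{b(2L-y)}\big).
\]
We require $|\varphi_L''|\le4\varphi_L'$ everywhere, $|\varphi_L''|\le b\varphi_L'$ for $y\ge1$, and that the higher derivatives be $O(\varphi_L')$. Let $\tilde Y$ be the piecewise linear interpolation of $Y$ at the integers, continued with slope $4$ on a last incomplete interval. Then $3\le\tilde Y'\le5$. Put
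\[
\cD_L=\int\varphi_L'(y)(z_1^2+D)\,dX,\qquad I_L=\int\varphi_L(X-\tilde Y)z_1z_2\,dX-\varphi_L(\infty)\frac P{\gamma^2\eps^3}.
\]

\begin{proposition}\label{mono}
On $[0,T^*]$ we have, with $c,C$ independent of $L$,
\begin{equation}\label{K1}
I_L'+c\,\cD_L\le C(\cL+\delta\cN)+C_L\fe .
\end{equation}
Moreover, there is a function $\Lambda=\cP(\lambda)+O(\eps^2)$ such that
\begin{equation}\label{K2}
\Lambda'\ge c\,\cN-C(\cL+\cD_L+\fe).
\end{equation}
\end{proposition}

\begin{proof}
Integrate \eqref{momz} against $\varphi_L(X-\tilde Y)$. The motion of the weight and the main part of $\cF$ contribute at most $-\int\varphi_L'(\frac32z_1^2+\frac52D)$. Far ahead, this absorbs the terms with $\mathcal R$, $\omega e$ and $\Sigma$. Elsewhere those terms are bounded by $\int\varphi_L'D+C\cL$. For the cubic term we use Lemma \ref{cubic}, with $\mu(Y')=C\int\chi_{Y'}(|\cS|+\omega^2)$ by \eqref{loc}. Far ahead $\mu\le C'm_0$ with an absolute constant $C'$, so this part is absorbed if $m_0$ was chosen small. Behind, $\mu$ grows polynomially by Lemma \ref{uniform}(b), so this part is $O(\cL)$. The modulation terms are $O(\cL+\delta\cN+\fe)$ by \eqref{modY} and \eqref{modl}. This proves \eqref{K1}.

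We have $\Phi_{1,X}\ge c\omega$ for $y\le-1$, and $\int_{y>-1}\omega e\lesssim\cD_L$. So \eqref{modl} gives
\[
\frac d{dT}\cP(\lambda)\ge c\int\omega z_1^2-C\eps^2\int\omega D-C(\cL+\cD_L+\delta\cN+\fe).
\]
To remove the second term, integrate \eqref{momz} against $\Phi_1$. By \eqref{loc} and Lemma \ref{uniform}(b), the integrals of $z_1z_2$ against $\Phi_1$, $\Phi_{1,X}$ and $\partial_\lambda\Phi_1$ are bounded at every time. The first two are also $O(\cN)$. Hence the time derivative of the weight and the modulation terms contribute $O(\cN+\fe)$. Since $\eps^2|z_1|\lesssim\alpha$, we obtain
\[
-\eps^2\frac d{dT}\int\Phi_1z_1z_2\ge c\,\eps^2\int\omega D-C(\alpha+\eps)\cN-C(\cD_L+\fe).
\]
Now take $\Lambda=\cP(\lambda)-C_1\eps^2\int\Phi_1z_1z_2$ with $C_1$ large.
\end{proof}

\subsection{The linearized problem}

We use the following theorem of Pego and Weinstein \cite{PW}. Let $0<a<2/\sqrt3$ and $L^2_a=L^2(e^{2ay}dy)$. The operator $\mathbf A=\partial_y(-\partial_y^2+4-6K_1)$ generates a strongly continuous semigroup on $L^2_a$. Its generalized kernel is spanned by $K_1'$ and $\partial_\lambda K_\lambda|_{\lambda=1}$, and the semigroup decays exponentially on the complementary spectral subspace.

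\begin{lemma}\label{linear}
For every $\beta>0$ there is $L\ge1$ such that, if $\delta,\alpha,\eps\le1/L$ and $[\tau-L,\tau]\subset[0,T^*]$, then
\[
\int_{\tau-1}^\tau\cL\,dT\le\beta\int_{\tau-L}^\tau\frac{\cN+\cD_L}{(1+\tau-T)^2}\,dT+\int_{\tau-L}^\tau\fe\,dT .
\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $L\to\infty$, and let $d^2$ be the left side. Then $d\to0$, by $|z|_*\le\delta$ and Lemma \ref{uniform}(b). Translate so that $\tau=0$ and $Y(0)=0$. By \eqref{modY} and \eqref{modl}, locally in time,
\[
Y(T)-4T\to0,\qquad\lambda'/d\to0\ \text{ in }L^1,
\]
and $(Y'-V)/d$ is bounded in $L^2$ up to a term that tends to zero in $L^1$.

The bound on $\cD_L$ shows that $z_1/d$ is bounded in $L^2H^1_{\rm loc}$ and that $\eps^2D/d^2\to0$ in $L^1_{\rm loc}$. By \eqref{eqz}, $z_1/d$ converges in $L^2_{\rm loc}$ to a function $Z$. In the variable $y=X-4T$ it satisfies
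\[
Z_T=\mathbf AZ+\nu(T)K_1',\qquad\int K_1Z\,dy=\int\zeta Z\,dy=0,\qquad T<0,
\]
for some $\nu\in L^2_{\rm loc}$. The bound on $\cN$ controls the tails of $\cL$, so $Z\ne0$. The two bounds together give
\[
\int_{-\infty}^0(1+|T|)^{-2}\|Z(T)\|^2_{L^2_1+L^2_{b/2}}\,dT<\infty .
\]
The semigroups on $L^2_1$ and $L^2_{b/2}$ agree on the intersection, and by duality $Z$ is given by Duhamel's formula. Start this formula at times tending to $-\infty$ at which the norm of $Z$ grows at most linearly. The exponential decay shows that $Z(T)$ lies in the generalized kernel. The two orthogonality conditions then force $Z=0$, a contradiction.
\end{proof}

\subsection{Persistence of the soliton}\label{close}

\begin{proposition}\label{next}
There are $\theta,\alpha_0>0$ with the following property. If $\alpha\le\alpha_0$ and the remainder of an admissible family advances at scale $\eps$, then the family can be enlarged to an admissible family by one soliton with $\kappa^\infty\ge\lambda_0\eps/4$.
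\end{proposition}

\begin{proof}
Fix $\theta$ small as required below, and suppose that the claim fails along a sequence with $\alpha_n\to0$. Choose $\eps_n$ so that $\eps_n/2$ is an advancing scale larger than half the supremum of all advancing scales. Then \eqref{stand} holds, and the analysis above applies.

Let $T_n\le T^*$ be finite times with $T_n\to\infty$. The frames centered at $(T_n,Y(T_n))$ have a limit $(U,\cS)$. Let $T_b\in(T_n-\theta,T_n)$ correspond to a generic time of this limit. Let $T_a\in(0,1)$ be a generic time of the initial limit. At a generic time, \eqref{eqS} and \eqref{kdvS} show that $I_L$ converges to
\[
\varphi_L(\infty)\sigma+\int\varphi_L(X-\tilde Y)(U-K_\lambda)^2\,dX .
\]
Hence $I_L(T_a)\le C_L\theta+o(1)$ and $I_L(T_b)\ge-o(1)$.

Sum Lemma \ref{linear} over unit intervals. An initial interval of length $L+1$ contributes $o(1)$, since the initial limit is an exact soliton. Combined with \eqref{K1}, and for small $\beta$, this gives
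\[
\int_{T_a}^{T_b}(\cL+\cD_L)\le C(\beta+\delta)\int_{T_a}^{T_b}\cN+C_L\theta+o(1).
\]
For small $\beta$ and $\delta$, inequality \eqref{K2} then yields
\[
c\int_{T_a}^{T_b}\cN\,dT\le\cP(\lambda(T_b))-\cP(1)+C_L\theta+o(1).
\]
In the limit, the first condition in \eqref{orth} reads $\int K_\lambda(U-K_\lambda)=0$. So the Rayleigh quotient of $-\partial_X^2-U$ at $\sech\lambda y$ equals $-\lambda^2$. By \eqref{max}, $\lambda(T_b)\le1+o(1)$. Also $\int_{T_b}^{T_n}\cN\lesssim\theta+o(1)$ by \eqref{loc}. With \eqref{modl} we conclude that, for large $n$,
\begin{equation}\label{gain}
\int_0^{T_n}\cN\,dT+|\lambda(T_n)-1|\le C_L\theta .
\end{equation}

We check that, for small $\theta$, all inequalities in \eqref{boot} are strict at $T_n$. For $\lambda$ and $Y$ this follows from \eqref{gain} and \eqref{modY}. By H\"older's inequality and Lemma \ref{uniform}(b),
\[
\int_{T_n-1}^{T_n}\int e^{-|y|}e\,dX\,dT\le C_L\theta^{1/3}.
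\]
Testing \eqref{eqz} with $g(X-Y(T_n))$ on this interval gives $|z(T_n)|_*\le C_L\theta^{1/6}$.

For $\cS^*$ we use the limit centered at $(T_n,Y(T_n))$. Choose a generic time in $(-2,-1)$ at which $\int\omega(U-K_\lambda)^2\le C_L\theta$. By \eqref{sh2}, at this time and for any large $L'$,
\[
\cS(\cdot,R_0-2)\le C'e^{-R_0}+Ce^{-cL'}+C_{L,L'}\theta,
\]
where $C'$ does not depend on $R_0$. By \eqref{growth} with $W=[R_0-2,R_0-1]$, and by \eqref{gain}, a bound of the same form holds on $(-1,0)\times(R_0-1,\infty)$. It is less than $m_0/2$ if $R_0$ and then $L'$ are large, and $\theta$ is small. Now (T) and (P) give the strict inequality.

It follows that $T^*=\infty$ for large $n$, since otherwise we could take $T_n=T^*$. As $T_n$ was arbitrary, $\int_0^\infty\cN<\infty$ for large $n$. For fixed $n$, the functions $\cN,\cL,\fe$ are bounded. So \eqref{modY} and \eqref{modl} show that the parameters are Lipschitz, $Y'-V\in L^2$ and $\lambda'\in L^1$. The proof of Lemma \ref{uniform}(c) gives $|x_{p+1}-x_j|\to\infty$ and $\iint\Omega\,\omega_{p+1}^2<\infty$. Hence also $\iint\Omega\jb{w-Q_{p+1}}^2<\infty$. The enlarged family is therefore admissible. In the notation of \eqref{stand}, $\kappa_{p+1}^\infty\ge\lambda_*\eps_n/2\ge\lambda_0\eps_n/4$, and $\eps_n$ exceeds every advancing scale. This is a contradiction.
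\end{proof}

\subsection{Proof of Theorem \ref{th}}

\begin{proof}
Choose $E_0$ so that $\alpha\le\alpha_0$. Start from the empty family. As long as the remainder $w^{(p)}$ has advancing scales, apply Proposition \ref{next} with a scale larger than half their supremum. Either the process stops, or $\kappa_p^\infty\to0$ by Lemma \ref{asym}(c). In both cases, for each small $\eps$, the remainder $w^{(p)}$ does not advance at scale $\eps$ once $p$ is large or final.

Put $\xi_j=\xi(\kappa_j^\infty)$. Replace $x_j$ by its average over $[t,t+1]$, which changes it by $o(1)$ and gives $x_j'\to\xi_j$. Repeat the construction for $q(-x,t)$ to obtain the solitons with negative speed. Then \eqref{param} holds.

Fix $\xi_0$, and choose $\xi_1\in(\xi_0,1)$ so that no $|\xi_j|$ lies in $(\xi_0,\xi_1]$. For large or final $p$, the difference $r-w^{(p)}$ tends to zero in $H^1\times L^2$ on $-2\le x\le\xi_1t$. Corollary \ref{record}(b) and \eqref{S3} give
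\[
\limsup_{t\to\infty}\ \sup_{0\le y\le\xi_1t}\int_t^\infty\big(k*\jb{w^{(p)}}^2\big)(y,s)\,ds\le C_\theta\eps^3 .
\]
Here $\eps$ is arbitrarily small. Using the same bound for $x<0$, we obtain
\begin{equation}\label{final}
\sup_{|y|\le\xi_0t}\int_t^{t+1}\!\!\int_{|x-y|\le2}\jb r^2dx\,ds\to0 .
\end{equation}
If we instead integrate the bound in $y$, with initial time $\max(t,|y|/\xi_0)$, we get
\[
\int_t^{2t}\!\!\int_{|x|\le\xi_0s}\jb r^2dx\,ds=o(t).
\]
A dyadic summation proves part II.

The function $r$ is bounded in $H^1\times L^2$ and uniformly continuous in $t$ with values in $H^{-3}$. So \eqref{final} implies that $r_1(y,t)\to0$ and $\int_y^{y+s}r_2\,dx\to0$, uniformly for $|y|\le\xi_0t$ and $|s|\le1$. Let $\vartheta_0$ be a continuous phase of $q/\prod q_{\xi_j}(x-x_j)$, so that $\partial_x\vartheta_0=r_2$. Part I holds with $\vartheta(x,t)=\int_x^{x+1}\vartheta_0(y,t)\,dy$.
\end{proof}

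\appendix

\section{A model problem for the front}\label{app}

Let $U$ be a solution in the class \eqref{kdv}, taken weakly continuous in $T$. Nothing is assumed as $X\to-\infty$. We use the Lax pair
\begin{equation}\label{lax}
\psi_{XX}=-(U+E)\psi,\qquad\psi_T=U_X\psi+(4E-2U)\psi_X,\qquad E\in\mathbb C .
\end{equation}

\begin{lemma}\label{laxlem}
Every solution of the first equation at one time extends to a solution of \eqref{lax} with $\psi,\psi_X$ continuous, and this extension is invertible between any two times. It satisfies
\begin{equation}\label{flux}
(|\psi|^2)_T+\mathsf F_X=0,\qquad\mathsf F=(|\psi|^2)_{XX}-6|\psi_X|^2-6\re E\,|\psi|^2 .
\end{equation}
If $J_X=-|\psi|^2$ and $J_T=\mathsf F$, then $J(T,-\infty)\in(-\infty,+\infty]$ is nonincreasing in $T$.
\end{lemma}

\begin{proof}
Let $W$ be the continuous potential with $W_X=U$ and $W_T=-U_{XX}-3U^2$. For $\Psi=(\psi,\psi_X+W\psi)$, system \eqref{lax} takes the form $\Psi_X=A\Psi$, $\Psi_T=B\Psi$. The matrix $A$ is a polynomial in $W$. The matrix $B$ does not contain $U_{XX}$ and belongs to $L^2_{\rm loc}$. For any smooth $W$,
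\[
A_T-B_X+[A,B]=(W_T+W_{XXX}+3W_X^2)\,\partial_WA .
\]
Mollify $W$ in $X$, so that the right side tends to zero in $L^1_{\rm loc}$. Solve the $T$ equation on a line $X=X_0$ on which the mollified $B$ converges in $L^1_{\rm loc}(dT)$. Then solve the $X$ equation and pass to the limit. This gives a fundamental matrix of \eqref{lax}. Identity \eqref{flux} is a direct calculation.

On a compact time interval, add a constant so that $J\ge1$ for $X\le0$. The bounded function $\mathsf h=-1/J$ satisfies
\[
\mathsf h_T+\mathsf h_{XXX}-6\re E\,\mathsf h_X=-6\,|(\psi/J)_X|^2\le0,\qquad X<0 .
\]
Average this smoothly over $-2R<X<-R$ and let $R\to\infty$.
\end{proof}

\begin{proposition}\label{speed}
Let $\mathcal I=(T_a,\infty)$ and $0<\lambda<\lambda(U)$. Suppose that on each compact time interval $\int_Y^\infty U^2<\lambda^3$ for some $Y$. If $V<4\lambda^2$, then $\int_{VT}^\infty U^2\,dX$ does not tend to zero as $T\to\infty$.
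\end{proposition}

\begin{proof}
Take $E=-\lambda^2$ and a time $T_0$ at which $-\partial_X^2-U+\lambda^2$ is not nonnegative. Let $\psi$ be the real solution that decays exponentially as $X\to+\infty$ at time $T_0$. It has a zero. By \eqref{flux} and Gronwall's inequality, its norms on unit intervals in $X>0$ change by a bounded factor in bounded time. So it decays at all times, and $J=\int_X^\infty\psi^2$ satisfies
\[
J_T=\mathsf F=(8\lambda^2-2U)\psi^2-4\psi_X^2 .
\]
By the Sobolev inequality, $\psi$ has no zero at a point $Y$ with $\int_Y^\infty U^2<\lambda^3$. Its zeros are simple. So the largest zero $X_0(T)$ is continuous until it possibly escapes to $-\infty$.

Since $\psi\in L^\infty H^2_{\rm loc}$ and $\psi_T\in L^2_{\rm loc}$, both $\psi$ and $X_0$ are locally H\"older continuous in $T$ with exponent $3/8$. Thus
\[
J(T+s,X_0(T+s))-J(T,X_0(T))\lesssim s^{9/8}+s^{3/4}\int_T^{T+s}\big(1+\|U\|_{L^\infty_{\rm loc}}\big)\,dT' .
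\]
Summing over fine partitions, we see that $J(T,X_0(T))$ is nonincreasing. If the zero escapes, Fatou's lemma bounds $J(T,-\infty)$ at that time, and Lemma \ref{laxlem} bounds it afterwards.

Suppose that $\int_{VT}^\infty U^2\to0$. Then $\psi$ has no zero in $X\ge VT$ for large $T$, so $J(T,VT)$ is bounded. The Riccati equation shows that $\mathsf w=-\psi_X/\psi$ tends to $\lambda$ uniformly in $X\ge VT$. For a smooth probability density $g$ supported in $(0,1)$,
\[
\frac d{dT}\int g(X-VT)\log|\psi|\,dX=\int g(X-VT)\big(U_X+(4\lambda^2+2U-V)\mathsf w\big)\,dX\to\lambda(4\lambda^2-V)>0 .
\]
This contradicts the boundedness of $J(T,VT)$.
\end{proof}

\begin{proposition}\label{rigid}
Let $\mathcal I=(-\infty,0)$, $U\not\equiv0$, $\lambda(U)\le\lambda$ and $V=4\lambda^2>0$. Suppose that for some $a>0$ and all $h>0$,
\[
\|U(T)\|_{L^2(VT+L,\infty)}\le C_he^{-aL},\qquad T\le-h,\quad L>0 .
\]
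Then $U(T,VT+\cdot)$ converges locally uniformly to a translate of $K_\lambda$ as $T\to-\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: $U$ is reflectionless.} The operator $-\partial_X^2-U(T)$ is bounded below, hence in the limit point case at both ends \cite{Ha}. Let $E=\mathsf k^2$ with $0<\im\mathsf k<a/4$ and $\re\mathsf k>a$. By Lemma \ref{laxlem}, square integrability at $-\infty$ is preserved forward in time. So a single solution $\psi$ of \eqref{lax} is the left Weyl solution at all times. In particular $\im(\bar\psi\psi_X)\le0$.

Put $\Theta=\mathsf kX+4\mathsf k^3T$. There are Jost solutions $\psi^\pm=e^{\pm i\Theta}(1+O(e^{-a(X-VT)}))$, and we write $\psi=A_+\psi^++A_-\psi^-$. The functions $a_\pm=e^{\mp i\Theta}(\psi_X\pm i\mathsf k\psi)$ tend to $\pm2i\mathsf kA_\pm$ as $X\to+\infty$, and
\[
\partial_Xa_\pm=-e^{\mp i\Theta}U\psi,\qquad(\partial_T-4\mathsf k^2\partial_X)a_\pm=e^{\mp i\Theta}(\partial_X\pm i\mathsf k)\big((U\psi)_X-3U\psi_X\big).
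\]
Testing on unit intervals that move to $+\infty$ shows that $A_\pm$ do not depend on $T$. On a line $X=VT+L$ with $L$ large, $|\psi^-/\psi^+|\to0$ as $T\to-\infty$, because $\im\mathsf k>0$ and $\im\mathsf k^3>0$. If $A_+\ne0$, then $\im(\psi_X/\psi)$ would be close to $\re\mathsf k>0$ there. Hence $A_+=0$.

\emph{Step 2: a pointwise inequality.} Let $\mathsf G(s)=-\psi_X/\psi$ with $E=-s^2$, where $\psi$ is the right Weyl solution for $\re s>0$ and the left one for $\re s<0$. By Step 1, the two pieces continue each other across the imaginary axis. So $\mathsf G$ is a Herglotz function. It is real and analytic on $\R\setminus[-\lambda,\lambda]$, and $\mathsf G(s)=s+o(1)$ as $s\to+\infty$. As in \cite{Ma},
\[
\mathsf G(s)=s+\int_{[-\lambda,\lambda]}\frac{d\nu(\varsigma)}{\varsigma-s},\qquad\nu\ge0 .
\]
Let $\nu_j$ be the moments of $\nu$. Expanding $\mathsf G_X=\mathsf G^2-s^2+U$ at infinity gives
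\[
U=2\nu_0,\qquad U_X=4\nu_1,\qquad U_{XX}+3U^2=8(\nu_2+\nu_0^2).
\]
For $s>\lambda$, the difference $\mathsf G(s)-\mathsf G(-s)$ is the reciprocal of the diagonal Green function, so it is positive. This means that $\int(\lambda^2-\varsigma^2)^{-1}d\nu\le1$. By the Cauchy--Schwarz inequality, $\nu_0^2\le\lambda^2\nu_0-\nu_2$. Therefore
\[
0\le U\le2\lambda^2,\qquad|U_X|\le2\lambda U,\qquad U_{XX}+3U^2\le VU .
\]

\emph{Step 3: the limit.} The last inequality shows that $\int_{VT+y}^\infty U\,dX$ is nonincreasing in $T$ for each $y$. It is bounded as $T\to-\infty$, and it is not identically zero. Hence $U(T,VT+\cdot)$ converges locally uniformly to a nonzero function. The limit is a bounded travelling wave of speed $V$ that decays at $+\infty$. It solves $U''+3U^2=VU$, so it is a translate of $K_\lambda$.
\end{proof}

\end{document}
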